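# A Deterministic Algorithm for Matching with Delays That Is Optimal on Every Metric Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Min-cost Perfect Matching with Delays (MPMD) problem, $2m$ requests appear over time in a metric space. They must be matched online, at a cost equal to the total distance plus the total waiting time.

We determine the competitive ratio of this problem on *every* metric space, up to a universal constant factor. It is $\Theta(\log N/\log\log N)$, where $N$ is the size of the largest approximate line in the space. The upper bound is attained by a single deterministic algorithm that knows nothing about the space. The lower bound holds even for randomized algorithms tailored to the space.

In particular, our algorithm is $O(\log n/\log\log n)$-competitive on all $n$-point spaces, regardless of the number of requests, and $O(1)$-competitive on all ultrametrics. The best previous deterministic bound for general spaces was $O(\log m)$.

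## 1 Introduction

Imagine two servers that pair up players for online games. The first one compares players by a single rating, so its players lie on a line. The second one cares about latency, and its players sit at the leaves of a hierarchy of cities, countries and continents. Both face the same dilemma: a player who is kept waiting may get a better opponent, but the wait itself is a cost.

Emek, Kutten and Wattenhofer [10] formalized this dilemma as *Min-cost Perfect Matching with Delays (MPMD)*. The known guarantees for general spaces depend on the number of points or of requests, and they say little about how the two servers differ. We show that the first server faces the hardest case of the problem and the second an easy one, and that one geometric parameter settles all other cases.

### 1.1 Problem Definition

There is a metric space $\mathcal X$ with distance function $\mathrm{dist}$. The input consists of $2m$ requests. A request $u$ appears at time $\mathrm{atime}(u)$ at a point of $\mathcal X$, and we write $\mathrm{dist}(u,v)$ for the distance between the points of $u$ and $v$. The *age* of $u$ at time $\tau$ is $\tau-\mathrm{atime}(u)$.

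An online algorithm may irrevocably match two unmatched requests that have arrived. It then pays their distance (the *connection cost*) and their ages (the *waiting cost*). Every request must be matched eventually. The competitive ratio is the supremum, over all inputs, of the algorithm's expected cost divided by the offline optimum $\mathrm{OPT}$. The adversary is oblivious.

An offline solution matches a pair as soon as both requests are present. Hence, $\mathrm{OPT}$ is the minimum cost of a perfect matching under
$$\mathrm{len}(u,v)=\mathrm{dist}(u,v)+|\mathrm{atime}(u)-\mathrm{atime}(v)|.$$
Logarithms are binary, and all hidden constants are universal.

### 1.2 Previous Work

For a known space with $n$ points and aspect ratio $\Delta$, Emek et al. [10] gave a randomized $O(\log^2 n+\log\Delta)$-competitive algorithm. Azar, Chiplunkar and Kaplan [3] reduced the ratio to $O(\log n)$. Ashlagi et al. [2] proved a randomized lower bound of $\Omega(\log n/\log\log n)$, using $\Theta(n)$ requests on a line.

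Deterministic algorithms for general spaces have been analyzed in terms of $m$. The first ratio, $O(m^{2.46})$ [8], was improved to $O(m)$ by the algorithm Greedy Dual of Bienkowski, Kraska, Liu and Schmidt [7], and to $O(m^{0.59})$ by Azar and Jacob-Fanani [5]. Dufay and Wattenhofer [9] achieved $O(\log^5 m)$. Recently, Ahmadian et al. [1] and Kuo [16] independently achieved $O(\log m)$. These bounds grow with the length of the input even when the space is fixed, and we know of no earlier deterministic bound that is polylogarithmic in $n$ alone.

Few particular spaces are understood. The deterministic ratio on two points is $3$ [11], and there is a deterministic $O(h)$-competitive algorithm for trees of height $h$ [3].

### 1.3 Our Contribution

Points $z_0,\dots,z_N$ form an *$N$-line* if, for some $u>0$,
$$\mathrm{dist}(z_i,z_j)\ge |i-j|\cdot u\quad\text{for all } i,j,\qquad\text{and}\qquad \sum_{i=1}^N \mathrm{dist}(z_{i-1},z_i)\le 12\,N u .$$
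That is, they are as spread out as equally spaced points of a line, and walking along them is only a constant factor longer. Let $\mathrm{line}(\mathcal X)$ be the supremum of all $N$ such that $\mathcal X$ contains an $N$-line, and let
$$f(N)=\frac{\log (N+4)}{\log\log (N+4)} .$$

We prove that **on every metric space $\mathcal X$, both the deterministic and the randomized competitive ratio of MPMD are $\Theta(f(\mathrm{line}(\mathcal X)))$** (Theorems 10 and 12). If $\mathrm{line}(\mathcal X)=\infty$, no finite ratio is possible. Our algorithm needs only the distances between the requests that have arrived. This has the following consequences.

- On no metric space does randomization, or advance knowledge of the space, help by more than a constant factor.
- If $k$ distinct points are requested, the ratio is $O(\log k/\log\log k)$. As $k\le\min\{n,2m\}$, this improves both the randomized $O(\log n)$ and the deterministic $O(\log m)$, and it matches the lower bound of [2].
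- The ratio is constant on all ultrametrics, and so on the leaves of hierarchically separated trees of any height. It is also constant if the connection cost is a fixed power $\theta<1$ of an arbitrary metric.

The algorithm has three layers. The first runs Greedy Dual [7] with the slowed growth of dual variables introduced in [1]. We do not execute the pairs it produces. Instead, we show that the *union* of the paths joining them is a forest of length $O(\mathrm{OPT})$. This is an online version of the pruning argument of Goemans and Williamson [14].

The second layer links requests greedily inside the components of this forest. Related delayed rules appear in [1, 5, 9]. Ours ignores the difference between arrival times, which is essential for bounds that do not depend on $m$. The third layer collects links of similar length in batches and rematches each batch optimally.

The lower bound adapts the multi-scale parity construction of [2]. Our results concern only the non-bipartite problem. The second and third layers rely on parity, and we do not determine the ratio of the bipartite variant.

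### 1.4 Alternative Approaches (That Fail)

One could embed the space into a tree [12] and run the algorithm of [3]. This needs randomness and advance knowledge, and the resulting guarantee depends on both the distortion and the height. Greedy Dual alone does not suffice either, as its ratio is $\Omega(m)$ on two points [7].

Another option is to treat time as one more dimension and to charge $O(\mathrm{OPT})$ for each scale of distances, which is in effect what the analyses of [1, 16] do. However, $\mathcal X\times\mathbb R$ contains arbitrarily long lines even if $\mathcal X$ is a single point. We therefore need a way of charging time only $O(1)$ times over all scales. It is provided by Lemma 7.

### 1.5 Related Work

The bipartite variant was studied in [2, 7, 16]. Other work replaces the waiting time by concave [1, 6], convex or size-based [13], or request-dependent [4] delay costs. Without delays, the deterministic ratio of online bipartite metric matching is linear in the number of requests [15].

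In metric geometry, spaces that avoid approximate lines are known to be closely related to snowflakes, i.e., to powers of metrics; see Tyson and Wu [17]. Lemma 1 is a quantitative statement of this type.

## 2 Lines and Chains

A *chain* is a sequence of points $x_0,\dots,x_q$. Its *steps* have lengths $\ell_i=\mathrm{dist}(x_{i-1},x_i)$. For $\Lambda\ge1$, a set of points is *$\Lambda$-bent* if every chain in it satisfies
$$\mathrm{dist}(x_0,x_q)^{1+1/\Lambda}\le 8\sum_{i}\ell_i^{\,1+1/\Lambda}.\tag{1}$$
For a finite set, this can be tested by computing shortest paths.

**Lemma 1.** *If a set contains no $N$-line and $\Lambda\ge\log(8N)$, then the set is $\Lambda$-bent.*

*Proof.* Suppose that (1) fails, and take a violating chain with the fewest steps. Scale distances so that $\mathrm{dist}(x_0,x_q)=1$. Let $\eta=2^{-\Lambda}\le 1/(8N)$, so that $\eta^{1/\Lambda}=1/2$.

Cut the chain into segments by repeatedly advancing to the first point at distance at least $\eta$ from the start of the current segment. An unfinished part may remain at the end. If the last step of a segment has length at least $\eta$, call this step a *jump*. Otherwise, call the segment *regular*; its ends are then at a distance in $[\eta,2\eta)$. Let $a$ be the total length of the jumps, and let $b$ be the sum of the distances between the ends of the regular segments.

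A regular segment is a proper part of the chain, so it satisfies (1). Therefore,
$$\frac a2+\frac b{16}\le\sum_i\ell_i^{\,1+1/\Lambda}<\frac18,$$
which gives $a<1/4$ and $b<2$.

Keep the jumps, and replace by a single step each regular segment, each part of a segment that precedes a jump, and the unfinished part. The new chain has length at most $b+2a+\eta\le3$. All its steps other than jumps are shorter than $2\eta$.

Let $\pi(x)=\mathrm{dist}(x_0,x)$. Let $J\subset\mathbb R$ be the union, over all jumps $(x,x')$, of the intervals between $\pi(x)$ and $\pi(x')$. Define $g(x)$ as the measure of $[0,\pi(x)]\setminus J$. The function $g$ is $1$-Lipschitz, $g(x_0)=0$ and $g(x_q)\ge 3/4$. Each step of the new chain changes $g$ by less than $2\eta\le1/(4N)$, as jumps do not change it at all.

For $j=0,\dots,N$, let $z_j$ be the first point of the new chain with $g(z_j)\ge j/(2N)$. Then $g(z_j)<j/(2N)+1/(4N)$, and so $\mathrm{dist}(z_i,z_j)\ge|i-j|/(4N)$. Moreover, $\sum_j\mathrm{dist}(z_{j-1},z_j)\le3$. These points form an $N$-line with $u=1/(4N)$, a contradiction. ∎

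In a bent set, short steps contribute little to covering a long distance. To quantify this, for $0<\delta'\le\delta$ we define the *discounted length*
$$\varphi_{\delta',\delta}(\ell)=\min\{\delta,\ \ell,\ \ell\,(\ell/\delta')^{1/\Lambda}\}.$$

**Lemma 2.** *The discounted length has the following properties.*

1. *If the ends of a chain in a $\Lambda$-bent set are at distance $D\ge\delta'/8$, then $\min\{D,\delta\}\le64\sum_i\varphi_{\delta',\delta}(\ell_i)$.*
2. *Let $\beta\ge2$, $c>0$ and $1\le c'\le2\beta^2$. For $k\in\mathbb Z$, let $\delta'_k=c\beta^k$ and $\delta_k=c'\delta'_k$. Then $\sum_k\varphi_{\delta_k',\delta_k}(\ell)=O(1+\Lambda/\log\beta)\cdot\ell$.*

*Proof.* For the first part, if some step has $\ell_i\ge\min\{D,\delta\}$, then its discounted length is at least $\min\{D,\delta\}/8$. Otherwise, all steps are shorter than both $D$ and $\delta$. By (1), $D\le8\sum_i\ell_i(\ell_i/D)^{1/\Lambda}$, and $(\ell_i/D)^{1/\Lambda}\le\min\{1,\,8(\ell_i/\delta')^{1/\Lambda}\}$.

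For the second part, the terms with $\delta_k\le\ell$ sum to at most $2\ell$. At most three terms have $\delta'_k<\ell<\delta_k$, and each is at most $\ell$. The remaining ones sum to at most $\ell\sum_{j\ge0}\beta^{-j/\Lambda}$. ∎

## 3 Algorithm Pair-Link-Match

Our algorithm, Pair-Link-Match (PLM), assigns each request a partner three times: the request is first *paired*, then *linked*, and finally *matched*. Only the last assignment is executed. Pairing determines which requests may interact. Linking finds nearby partners before too much waiting accumulates. The final rematching shortens the connections.

### 3.1 Algorithm Description

PLM keeps an estimate $\Lambda$, initially $32$. After each arrival, it doubles $\Lambda$ until the set of requested points is $\Lambda$-bent. By Lemma 1, finitely many doublings suffice.

**Pairing.** The requests that have arrived are partitioned into *active sets*, and a new request forms a singleton set. An active set $S$ is *growing* if $|S|$ is odd. While $S$ is growing, its variable $y_S$, initially zero, increases at rate $1/2$.

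The *load* of an edge $e=(u,v)$ is the sum of $y_S$ over all current and former active sets $S$ that contain exactly one of $u$ and $v$. When an edge between two active sets has load $\mathrm{len}(e)$, PLM *marks* it and merges the two sets. If both sets were growing, each has one unpaired request, and PLM *pairs* these two requests. The *path of the pair* is the unique path of marked edges between them.

The other two layers run in a separate *copy* for each value of $\Lambda$. A new pair is handed, together with its path, to the copy for the current value. A copy keeps working on its own requests after $\Lambda$ has been doubled. The copy for value $\Lambda$ uses the parameter $\sigma=\Lambda^{1/5}\ge2$.

**Linking.** The *backbone* of a copy is the union of the paths that it has received so far. The connected components of the backbone are called *groups*. A request that was handed to the copy and is not yet linked is *pending*. PLM *links* two pending requests of the same group as soon as their distance $\ell$ and the larger of their ages $a$ satisfy $\ell\le\sigma^4a$. We call $\ell$ the length of the link.

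**Matching.** If $\ell\le\sigma^2a$, the two linked requests are matched at once. Otherwise, they enter *buffer* $k$ of the copy, where $k$ is the integer with $\sigma^{k-1}<\ell\le\sigma^k$. At each multiple of $H_k=\sigma^{k-2}$, the contents of buffer $k$, called a *batch*, are matched by a perfect matching of minimum total distance.

Simultaneous events are processed in the order given in Algorithm 1, and remaining ties are broken by any fixed rule.

```
Algorithm 1: Pair-Link-Match

Request u arrives:
    make {u} an active set
    while the requested points are not Λ-bent:  Λ ← 2Λ

An edge e between two active sets has load len(e):
    mark e and merge the two sets
    if both were growing:
        pair their unpaired requests
        hand the pair and its path to the copy for Λ

Pending requests u, v of one group satisfy ℓ ≤ σ⁴·a:
    link u with v
    if ℓ ≤ σ²·a:  match u with v
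    else:         put u and v into buffer ⌈log_σ ℓ⌉

The time is a multiple of σ^(k−2):
    match the requests of buffer k optimally

Between events:
    increase y_S at rate 1/2 for every growing set S
```

### 3.2 Pair-Link-Match Properties

The following facts are immediate by induction over the events.

**Observation 3.** *Once all events at a given time have been processed:*

1. *The marked edges form a forest whose components are the active sets.*
2. *A growing set has exactly one unpaired request, and other active sets have none. Paired requests lie in the same active set.*
3. *Every group contains an even number of pending requests.*
4. *If $u$ and $v$ are pending in the same group, then $\mathrm{dist}(u,v)$ exceeds $\sigma^4$ times the age of each of them.*
5. *The points of the backbone of the copy for $\Lambda$ form a $\Lambda$-bent set.*

## 4 Correctness

The next lemma is the usual duality argument of [1, 7], which we include for completeness. Let $Y$ denote the final value of $\sum_S y_S$.

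**Lemma 4.** *Every request is paired, and $Y\le\mathrm{OPT}$. The ages of the requests at the times when they are paired sum to $2Y$.*

*Proof.* When $v$ arrives, the load of an edge $(u,v)$ is at most half of the age of $u$, and so at most $\mathrm{len}(u,v)$. Once the load of an edge reaches its length, its endpoints share an active set and the load stops growing. Thus, no load ever exceeds the length of its edge.

An optimal matching has an edge leaving every odd set, so $\sum_Sy_S\le\mathrm{OPT}$ at all times. By Property 2, this sum grows at half the number of unpaired requests. Hence, no request stays unpaired forever, and the last claim follows too. ∎

**Lemma 5.** *PLM outputs a perfect matching.*

*Proof.* By Lemma 4, every request becomes pending. By Property 3, a pending request always has another one in its group, and by Property 4, this cannot go on forever. So every request is linked. A batch consists of whole links, and thus has a perfect matching. ∎

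## 5 Cost Analysis

We first show that the backbones have length $O(\mathrm{OPT})$. Next, we use a backbone to bound the length of spanning forests on recently arrived requests. This single bound then yields both the waiting cost and the connection cost.

### 5.1 Length of the Backbone

An edge *crosses* time $s$ if exactly one of its endpoints has arrived by time $s$. An edge $e$ crosses a set of times of measure at most $\mathrm{len}(e)$.

**Lemma 6.** *Let $F^*$ be the union of the paths of all pairs. Then $\mathrm{len}(F^*)\le4\cdot\mathrm{OPT}$.*

*Proof.* Let $\deg(S)$ be the number of edges of $F^*$ with exactly one endpoint in $S$. The final load of a marked edge equals its length, so
$$\mathrm{len}(F^*)=\frac12\int\sum_{S\text{ growing at }\tau}\deg(S)\,\mathrm d\tau .$$
Fix a time $\tau$. Let $g(\tau)$ be the number of growing sets, and let $c(\tau)$ be the number of edges of $F^*$ that cross $\tau$.

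Consider a non-growing active set $S$. Its requests are paired among themselves, and the paths of these pairs stay inside $S$. The path of any other pair either avoids $S$, or enters and leaves it by two different edges. Thus, $\deg(S)\ne1$.

Let $G$ be the graph whose vertices are the active sets at time $\tau$ and whose edges are the edges of $F^*$ between different active sets. By Property 1, $G$ arises from a forest by contracting subtrees and deleting edges and vertices, so it is a forest. In a forest, the sum of $(\text{degree}-2)$ over the non-isolated vertices is at most zero. Hence, the degrees in $G$ of the growing sets sum to at most $2g(\tau)$ plus the number of non-growing leaves.

Each non-growing leaf $S$ has $\deg(S)\ge2$, so it is incident to an edge that crosses $\tau$. After adding the crossing edges incident to growing sets, we get
$$\sum_{S\text{ growing at }\tau}\deg(S)\le2g(\tau)+c(\tau).$$
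As $\frac12\int g(\tau)\,\mathrm d\tau=Y$ and $\int c(\tau)\,\mathrm d\tau\le\mathrm{len}(F^*)$, we obtain $\mathrm{len}(F^*)\le2Y+\mathrm{len}(F^*)/2$. Lemma 4 completes the proof. ∎

### 5.2 Spanning Recent Requests

Until Section 5.5, we fix one copy, with parameters $\Lambda=\sigma^5$ and $\lambda=12\sigma^4$. Let $F\subseteq F^*$ be its final backbone.

Two recent requests of one group may be connected only through the distant past. Each of them then lies on a strand of the backbone that reaches back in time, and we charge their connection to these strands. The next definition ensures that a strand is charged essentially at one scale.

For a time $s$, the *anchors* of $s$ are the later endpoints of the edges of $F$ that cross $s$. Let $A_s$ be the set of anchors. By Lemma 6,
$$\int|A_s|\,\mathrm ds\le4\cdot\mathrm{OPT}.\tag{2}$$
For $p,q\in A_s$, let $t_{pq}$ be the first time when they belong to the same group, or $\infty$ if this never happens. Give the pair the weight
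$$\omega_s(p,q)=\max\{\mathrm{dist}(p,q),\ \lambda\,(t_{pq}-s)\}.$$
Fix a minimum spanning forest of the pairs of finite weight, and call its edges the *bridges* of $s$. There are at most $|A_s|$ of them.

For $\tau>s$, a bridge of $s$ is *open* at $\tau$ if its weight is at most $\lambda(\tau-s)$. Let $B(s,\tau)$ be the total weight of the open bridges. An open bridge joins two anchors of one group at time $\tau$. Conversely, two anchors of one group that are at distance at most $\lambda(\tau-s)$ are connected by open bridges, since the forest is minimum.

**Lemma 7.** *Let $s<\tau$ and $0<\delta'\le\delta\le\lambda(\tau-s)/6$. Consider the groups at time $\tau$. Let $Z$ be a set of backbone requests that arrived in $(s,\tau]$, such that any two of them in the same group are at distance more than $\delta'$. Join two requests of $Z$ if they are in the same group and at distance at most $\delta$, and let $\mathrm{msf}(Z)$ be the total distance of a minimum spanning forest of this graph. Then*
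$$\mathrm{msf}(Z)=O\Big(B(s,\tau)+\sum_{e}\varphi_{\delta',\delta}(\mathrm{dist}(e))\Big),$$
*where the sum is over the edges of $F$ whose endpoints both arrived in $(s,\tau]$.*

*Proof.* It suffices to treat each group separately, with its own edges and open bridges. Call the requests of $Z$ *terminals*. Deleting isolated terminals does not change $\mathrm{msf}(Z)$, and afterwards
$$|Z|\le2\,\mathrm{msf}(Z)/\delta'.\tag{3}$$

Remove from the group all requests that arrived by time $s$. The group falls apart into trees, which we call *pieces*. If there are at least two pieces, then each of them has an edge to a removed request, and so contains an anchor of $s$.

Let $\varphi(P)$ be the total discounted length of the edges of a piece $P$. A piece is *large* if it has two requests at distance more than $\delta$, and *small* otherwise. By Property 5 and Lemma 2, a large piece satisfies $\delta=O(\varphi(P))$.

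We build an auxiliary graph $\Gamma$, measuring its edges by the truncated distance $\min\{\mathrm{dist},\delta\}$. If there is only one piece, we perform only the first step.

1. In each piece $P$, list the terminals in depth-first order and join consecutive ones. The corresponding tree paths use each edge at most twice. By Lemma 2, this costs $O(\varphi(P))$.
2. In each small piece $P$ that has terminals, choose an anchor and join it to one terminal. The cost is either below $\delta'/8$ or, by Lemma 2, $O(\varphi(P))$.
3. Add the open bridges of the group. Their cost is at most their weight. They partition the anchors of the group into *clusters*, and anchors of different clusters are at distance more than $6\delta$.
4. Join the large pieces that have terminals in a chain, using edges between terminals. This costs at most $\delta=O(\varphi(P))$ per piece.
5. For each cluster, check whether it contains the chosen anchor of a small piece that has a terminal $p$ within distance $\delta$ of a terminal $q$ of a large piece. If so, add one such edge $(p,q)$.

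To bound the cost of the last step, note that each $q$ is within distance $2\delta$ of an anchor of its cluster. The terminals $q$ used by different clusters are therefore at distance more than $2\delta$. If a large piece $P$ contains $j$ of them, a depth-first traversal and Lemma 2 give $(j-1)\delta=O(\varphi(P))$. Hence, $j\delta=O(\varphi(P))$.

We claim that any two terminals at distance at most $\delta$ are connected in $\Gamma$. If they lie in one piece, or both in large pieces, this follows from Steps 1 and 4. If both lie in small pieces, the chosen anchors of these pieces are within distance $3\delta$, so they belong to one cluster. If exactly one lies in a small piece, then Step 5 has connected the cluster of that piece to the chain of large pieces.

By doubling a spanning tree and shortcutting, the terminals of each component of $\Gamma$ can be spanned at a truncated cost of at most twice the cost of that component. By Kruskal's algorithm, a minimum spanning tree of these terminals under the truncated distance contains a minimum spanning forest of their pairs at distance at most $\delta$. Thus,
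$$\mathrm{msf}(Z)\le O\Big(B(s,\tau)+\sum_P\varphi(P)\Big)+2\,|Z|\cdot\frac{\delta'}{8}.$$
By (3), the last term is at most $\mathrm{msf}(Z)/2$, and the lemma follows. ∎

### 5.3 Waiting Cost

Let $W$ be the sum of the ages of the copy's requests at the times when they are linked. A link is at most $\sigma^4$ times longer than the age of its older request, so the total length of all links is at most $\sigma^4W$.

**Lemma 8.** *$W=O(\sigma)\cdot\mathrm{OPT}$, and the waiting cost of the copy is $O(\sigma^4)\cdot\mathrm{OPT}$.*

*Proof.* By Lemma 4, the time spent before pairing contributes at most $2\cdot\mathrm{OPT}$ to $W$. It remains to integrate the number of pending requests.

Fix a time $\tau$, and take a minimum spanning tree, under $\mathrm{dist}$, of the pending requests of each group. By Property 3, the number of pending requests is at most twice the number of tree edges. By Property 4, these edges have positive lengths. For $j\in\mathbb Z$, let $m_j(\tau)$ be the number of tree edges with length in $(2^{j-1},2^j]$.

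Fix $j$ and consider the endpoints of these $m_j(\tau)$ edges. By Property 4, they arrived after time $s=\tau-2^j/\sigma^4$. In each group, choose a maximal subset of the endpoints with pairwise distances above $2^{j-1}$, and let $Z$ be the union of these subsets.

Split the pending requests of each group into *classes*, the components formed by the pairs at distance at most $2^{j-1}$. The $m_j(\tau)$ edges form a forest on the classes. Every endpoint has a member of $Z$ within distance $2^{j-1}$, and hence in its own class. This has two consequences: $|Z|\ge m_j(\tau)$, and every member of $Z$ has another member of its group within distance $2^{j+1}$.

With $\delta'=2^{j-1}$ and $\delta=2^{j+1}$, we thus have $\mathrm{msf}(Z)\ge m_j(\tau)\cdot2^j/4$. Since $\lambda(\tau-s)=12\cdot2^j=6\delta$, Lemma 7 applies and gives
$$m_j(\tau)=O(2^{-j})\cdot\Big(B(s,\tau)+\sum_e\varphi_{2^{j-1},2^{j+1}}(\mathrm{dist}(e))\Big).$$

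We now integrate over $\tau$ and sum over $j$. A fixed edge $e$ occurs in the sum above for a period of length at most $2^j/\sigma^4$. By the second part of Lemma 2, its total contribution is $O(\Lambda/\sigma^4)\cdot\mathrm{dist}(e)$. By Lemma 6, all edges together contribute $O(\sigma)\cdot\mathrm{OPT}$.

For the first term, we change the variable from $\tau$ to $s$. A bridge of $s$ with weight $\omega$ is counted only if $\omega\le12\cdot2^j$, so it contributes
$$\sum_{j:\ 2^j\ge\omega/12}O(2^{-j})\cdot\omega=O(1).$$
By (2), all bridges together contribute $O(\mathrm{OPT})$. This proves the bound on $W$.

Finally, the two requests of a link of length $\ell$ wait in buffer $k$ for at most $H_k<\ell/\sigma$ each. The waiting cost is therefore at most $W+2\sigma^3W$. ∎

### 5.4 Connection Cost

**Lemma 9.** *The connection cost of the copy is $O(\sigma^4+\Lambda/\log\sigma)\cdot\mathrm{OPT}$.*

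*Proof.* The links that are matched at once have total length at most $\sigma^2W$.

Consider a batch of buffer $k$ that is matched at time $\tau$. Its links were created after time $\tau-H_k$. At that point their requests had ages below $\sigma^k/\sigma^2=H_k$, so they arrived after time $\tau-2H_k$.

In each group, choose a maximal subset of the batch with pairwise distances above $H_k$, and let $Z$ be the union of these subsets. Attach every other request of the batch to a member of $Z$ in its group within distance $H_k$. Set $\delta'=H_k$ and $\delta=2\sigma^k$.

The two requests of a link are represented by members of $Z$ at distance at most $\sigma^k+2H_k\le\delta$. Hence, the attachments and the forest defining $\mathrm{msf}(Z)$ form a forest on the batch in which every link lies inside one tree. Each tree thus has an even number of requests. Doubling and shortcutting turns it into an even cycle, and the cheaper of the two perfect matchings of this cycle costs at most the length of the tree.

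So the batch costs at most $\mathrm{msf}(Z)$ plus $H_k$ per request. As in the proof of Lemma 8, the latter terms sum to at most $2\sigma^3W$ over all batches.

To bound $\mathrm{msf}(Z)$, we apply Lemma 7 with $s$ drawn uniformly from $[\tau-3H_k,\tau-2H_k]$. This is allowed because $6\delta=12\sigma^2H_k\le\lambda(\tau-s)$.

For a fixed $k$, an edge $e$ of $F$ is counted for at most three batches. By the second part of Lemma 2 with $\beta=\sigma$, its contribution over all $k$ is $O(1+\Lambda/\log\sigma)\cdot\mathrm{dist}(e)$. By Lemma 6, all edges together contribute $O(\Lambda/\log\sigma)\cdot\mathrm{OPT}$.

For a fixed $k$, the ranges of $s$ for different batches have disjoint interiors, and only bridges of weight at most $3\lambda H_k$ are counted. The averaged terms $B(s,\tau)$ therefore sum to at most
$$\int\sum_{\text{bridges }b\text{ of }s}\ \ \sum_{k:\ 3\lambda H_k\ge\omega_s(b)}\frac{\omega_s(b)}{H_k}\,\mathrm ds\ \le\ 6\lambda\int|A_s|\,\mathrm ds\ =\ O(\sigma^4)\cdot\mathrm{OPT},$$
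where we used (2). Together with $W=O(\sigma)\cdot\mathrm{OPT}$, this proves the lemma. ∎

### 5.5 Bounding the Competitive Ratio

**Theorem 10.** *If $U$ is the set of requested points, the cost of PLM is $O(f(\mathrm{line}(U)))\cdot\mathrm{OPT}$. In particular, PLM is $O(f(\mathrm{line}(\mathcal X)))$-competitive on every metric space $\mathcal X$.*

*Proof.* By Lemmas 8 and 9, the copy for value $\Lambda$ costs
$$O(\Lambda^{4/5}+\Lambda/\log\Lambda)\cdot\mathrm{OPT}=O(\Lambda/\log\Lambda)\cdot\mathrm{OPT}.$$
The values are distinct powers of two, so the total cost is $O(\Lambda^*/\log\Lambda^*)\cdot\mathrm{OPT}$, where $\Lambda^*$ is the final value.

Let $N=\mathrm{line}(U)+1$. By Lemma 1, the estimate is never doubled once it is at least $\log(8N)$. Hence, $\Lambda^*\le\max\{32,\,2\log(8N)\}$. ∎

**Corollary 11.** *The competitive ratio of PLM is*

1. *$O(f(\min\{n,2m\}))$ for $2m$ requests in an $n$-point space;*
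2. *$O(1)$ on every ultrametric;*
3. *$O(1/(1-\theta))$ if $\mathrm{dist}=d^{\theta}$ for a metric $d$ and $0<\theta<1$.*

*Proof.* The first claim holds because the points of a line are distinct.

For the other two, we bound $\Lambda^*$ directly. Let $D$ be the distance between the ends of a chain. If some step has length at least $D$, then (1) holds. In an ultrametric, this is always the case. If $\mathrm{dist}=d^\theta$ and all steps are shorter than $D$, then for $\Lambda\ge\theta/(1-\theta)$ the triangle inequality for $d$ gives
$$\sum_i(\ell_i/D)^{1+1/\Lambda}\ge\sum_i(\ell_i/D)^{1/\theta}\ge1 .$$ ∎

## A Tightness of the Analysis

We show that Theorem 10 cannot be improved on any metric space. The idea of the construction comes from the lower bound of Ashlagi et al. [2] for the line.

**Theorem 12.** *If $\mathcal X$ contains an $N$-line, then every randomized algorithm for MPMD on $\mathcal X$ has competitive ratio $\Omega(f(N))$, even if it knows $\mathcal X$.*

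*Proof.* We may assume that $N\ge2$. Let $K$ be the largest integer with $(2K)^K\le N$, so that $K=\Theta(f(N))$. Set $\gamma=2K$ and $M=\gamma^K$.

Take every $\lfloor N/M\rfloor$-th point of the line, and rescale distance and time by a common factor. As $\lfloor N/M\rfloor\ge N/(2M)$, this gives points $z_0,\dots,z_M$ with
$$\mathrm{dist}(z_i,z_j)\ge|i-j|\qquad\text{and}\qquad\sum_i\mathrm{dist}(z_{i-1},z_i)\le24M .$$

The input consists of consecutive phases $i=0,\dots,K-1$, where phase $i$ lasts for time $\gamma^i$. At the start of phase $i$, we split $[0,M]$ into intervals of length $\gamma^i$. For each such interval $[p,q]$, independently with probability $1/2$, we issue one request at $z_p$ and one at $z_q$.

To bound the optimum, sort all requests by the indices of their points and match consecutive ones. The connection cost is at most $24M$, and the waiting cost is at most the sum of all arrival times. Phase $0$ starts at time $0$. Phase $i\ge1$ starts by time $2\gamma^{i-1}$ and has at most $2M/\gamma^i$ requests. Hence, $\mathrm{OPT}\le24M+4KM/\gamma=26M$.

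Now fix a deterministic algorithm and a phase $i$. For $x\in[0,M]$, let $\Phi_\tau(x)$ be the parity of the number of requests that are waiting at time $\tau$ at points with index less than $x$. Let $\Phi$ be this function right after the arrivals of the phase, before any further match is made. Apart from endpoints, these arrivals flip the parity on each interval independently with probability $1/2$.

Combine the intervals into $M/(2\gamma^i)$ disjoint blocks of two adjacent intervals. Call a block *mixed* if $\Phi$ takes each of its two values on a subset of the block of measure at least $\gamma^i/2$. Whatever happened in the earlier phases, a block is mixed with probability at least $1/2$. Let $b$ be the number of mixed blocks.

Let $\tau$ be a moment of the phase at which the number $w$ of waiting requests is smallest. The waiting cost of the phase is at least $w\gamma^i$. The function $\Phi_\tau$ is constant in the interior of all but at most $w$ blocks, so it differs from $\Phi$ on a set of measure at least $(b-w)\gamma^i/2$.

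Matching requests at $z_p$ and $z_q$ flips the parity on a set of measure $|p-q|\le\mathrm{dist}(z_p,z_q)$. The connection cost of the phase is therefore at least $(b-w)\gamma^i/2$. Altogether, the phase costs at least $b\gamma^i/2$, which is at least $M/8$ in expectation.

Every deterministic algorithm thus has expected cost at least $KM/8$. By averaging over its random bits, so does every randomized one. Since $\mathrm{OPT}\le26M$ on every input that we generate, the competitive ratio is at least $K/208$. ∎
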